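\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\Ll{\mathcal L}
\newcommand\Pp{\mathcal P}
\newcommand\W{\mathcal W}
\newcommand\Rr{\mathcal R}
\newcommand\M{\mathcal M}
\newcommand\D{\mathcal D}
\newcommand\T{\mathcal T}
\newcommand\V{\mathcal V}
\newcommand\e{\mathrm e}
\newcommand\di{\mathrm d}
\newcommand\tr{\operatorname{tr}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\wick[1]{{:}#1{:}}
\newcommand\HS{\mathrm{HS}}

\title{Return to equilibrium for the thermal $P(\phi)_2$ quantum field}
\author{Claude}
\date{Autonomous unpublished manuscript}

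\begin{document}
\maketitle

\begin{abstract}
We prove that the $P(\phi)_2$ quantum field on the line, without cutoffs, returns to equilibrium at every positive temperature and for every interaction polynomial that is bounded below. On the orthogonal complement of the equilibrium vector the Liouvillian has purely absolutely continuous spectrum. For a dense class of observables, time correlations decay at least as fast as $|t|^{-1/4}$. The proof rests on a Ward identity for Lorentz boosts, in which the term that breaks the symmetry is controlled by Bogoliubov's method.
\end{abstract}

\noindent\emph{Key words:} return to equilibrium, KMS state, Liouvillian, $P(\phi)_2$ model.\\
\emph{2020 Mathematics Subject Classification.} Primary 81T08, 82C10; Secondary 81T28, 46L55.

\tableofcontents

\section{Introduction}

An infinite system in thermal equilibrium is expected to recover from any local disturbance under its own Hamiltonian dynamics. This property, called return to equilibrium \cite{Rob}, amounts to the decay in time of equilibrium correlations. Such decay is a standing hypothesis in the theory of stability of equilibrium states \cite{HKT} and in the analysis of thermal fields at large times \cite{BB}. It has been established for free fields and for a variety of local perturbations of them, e.g., \cite{BM,Maa,JP,BFS}. In those works the interaction is concentrated in a bounded region, and the disturbance is carried away by free waves. Much less is known when the interaction is translation invariant, so that there is no region in which the motion is free.

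In this article we prove return to equilibrium for the $P(\phi)_2$ model, the scalar relativistic field in one space dimension with formal Hamiltonian
\begin{equation}\label{formal}
H=\int_\R\Bigl(\tfrac12\Pi^2+\tfrac12(\partial_x\phi)^2+\tfrac12m^2\phi^2+\wick{P(\phi)}\Bigr)\di x .
\end{equation}
Here $m>0$, and $P$ is a real polynomial that is bounded below. We make no assumption on the size of $P$ or on the inverse temperature $\beta\in(0,\infty)$.

The equilibrium state of this model was constructed by H{\o}egh-Krohn in 1974 \cite{HK}, and on the algebra of local observables by G\'erard and J\"akel \cite{GJ1,GJ2}. It is known to cluster in space and to satisfy the relativistic KMS condition \cite{JR}. To our knowledge, even its ergodicity in time has remained open, for every $P$ of degree at least four. In perturbative quantum field theory, Drago, Faldino and Pinamonti \cite{DFP} obtained return to equilibrium for interactions of compact spatial support, and found that the order by order statement fails once the spatial cutoff is removed. For quantum spin systems, Ampelogiannis and Doyon \cite{AD} proved ergodicity along almost every ray in space-time, which gives no information on a prescribed ray such as the time axis.

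Let us describe the setting; details are in Section~\ref{secmodel}. We write $\omega$ for the equilibrium state, and $\tau_t$ and $\alpha_x$ for the translations in time and space. In the GNS representation $(\mathcal H,\Omega)$ of $\omega$ the observables generate a von Neumann algebra $\M$, and
\begin{equation}\label{LP}
\tau_t\alpha_x(A)\Omega=\e^{i(t\Ll+x\Pp)}A\Omega,\qquad A\in\M ,
\end{equation}
with commuting self-adjoint operators $\Ll$ and $\Pp$. The operator $\Ll$ is the Liouvillian. We let $\W\subset\M$ be the linear span of the time zero Weyl operators with smooth, compactly supported test functions.

The argument goes as follows. A Lorentz boost of small rapidity $v$ moves the point $(t,0)$ sideways by about $vt$. If $\omega$ were invariant under boosts, this would convert clustering in space into clustering in time. That is how one argues in the vacuum \cite{Mai}. Narnhofer and Thirring \cite{NT} used Galilei boosts in the same spirit for fermions with a regularized interaction, where the tracial state is invariant. A thermal state, however, is not invariant under boosts \cite{O}.

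What we use instead is that a correlation at time $t$ involves only an interval of length of order $|t|$, because the speed of propagation is finite. On that interval the boost is generated by
\begin{equation}
e(g)=\int g(x)\,T^{00}(x)\,\di x ,
\end{equation}
where $T^{00}$ is the energy density and $g$ is a compactly supported function with $g(x)=x$ on the interval. The time derivative of $e(g)$ depends only on $g'$. As in the Mermin--Wagner theorem \cite{MW}, it follows that the boost changes the state on the interval by only $O(v\sqrt{|t|})$. This is much less than the displacement $v|t|$. Hence a correlation at time $t$ is nearly constant in space over distances small compared with $\sqrt{|t|}$, and clustering in space forces it to be small. In physical terms, thermal fluctuations of the velocity sweep the medium past the observer, a mechanism familiar from the theory of turbulence \cite{Kr}.

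The operators $e(g)$ and their commutators were used by Cannon and Jaffe \cite{CJ} and by Rosen \cite{Ros} to prove the Lorentz covariance of the model. We need only two identities between quadratic forms, which we prove in Section~\ref{secdens}. All computations with unbounded operators are done on a large circle, with bounds that do not depend on its length.

Our main theorem describes the spectrum of the Liouvillian.

\begin{theorem}\label{thmac}
For every $m>0$, every $\beta\in(0,\infty)$, and every real polynomial $P$ that is bounded below, the restriction of $\Ll$ to $\{\Omega\}^\perp$ has purely absolutely continuous spectrum. In particular, $0$ is the only eigenvalue of $\Ll$, and it is simple.
\end{theorem}

\begin{corollary}[Return to equilibrium]\label{correturn}
For all $A,B\in\M$ and every normal state $\varphi$ on $\M$,
\begin{equation}
\lim_{t\to\pm\infty}\omega(B\,\tau_t(A))=\omega(B)\,\omega(A),\qquad
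\lim_{t\to\pm\infty}\varphi(\tau_t(A))=\omega(A).
\end{equation}
\end{corollary}

The normal states include all states obtained from $\omega$ by local operations, and the equilibrium states of all bounded perturbations of the dynamics.

We also obtain a rate. Recall that by the KMS condition $t\mapsto\omega(B\,\tau_t(A))$ extends analytically to the strip $0<\operatorname{Im}t<\beta$.

\begin{theorem}\label{thmrate}
For $A,B\in\W$ there is a constant $c$ such that
\begin{equation}\label{rate}
\bigl|\omega(B\,\tau_{t+i\beta/2}(A))-\omega(B)\,\omega(A)\bigr|\le c\,(1+|t|)^{-1/4},\qquad t\in\R .
\end{equation}
The same bound holds for $\omega(B\,\tau_t(A^\theta))-\omega(B)\,\omega(A)$, where $A^\theta=\int\theta(s)\,\tau_s(A)\,\di s$ and $\theta$ is any Gaussian probability density, with $c$ depending also on $\theta$.
\end{theorem}

Finally, the Kubo formula for the response to a bounded perturbation converges without a damping factor, and gives the isothermal susceptibility.

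\begin{corollary}\label{corkubo}
For all $A,B\in\M$,
\begin{equation}
\lim_{R\to\infty}\,i\int_0^R\omega([\tau_t(A),B])\,\di t
=\int_0^\beta\omega(B\,\tau_{is}(A))\,\di s-\beta\,\omega(B)\,\omega(A).
\end{equation}
\end{corollary}

These results concern normal states, and say nothing about the thermalization of states that differ from $\omega$ throughout space. We do not claim that the exponent in \eqref{rate} is optimal. The dimension enters in an essential way: in $d$ space dimensions the factor $\sqrt{|t|}$ above becomes $|t|^{d/2}$, which is small compared with $|t|$ only for $d=1$.

\section{The $P(\phi)_2$ field on the line and on the circle}\label{secmodel}

We recall the known results on the model that we shall use, and then show that the equilibrium state on the line is the limit of periodic Gibbs states. The parameters $m$, $P$ and $\beta$ are fixed throughout, and constants may depend on them.

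Wick ordering $\wick{\,\cdot\,}$ always refers to the vacuum covariance of mass $m$ on the line, or on the plane for Euclidean fields. Ordering with respect to a periodic or thermal covariance only replaces a polynomial $Q$ by $\e^{a\partial^2}Q$, with a finite constant $a$. In particular, the class of models does not depend on this convention.

\subsection{The thermal field on the line}

The time zero fields satisfy $[\phi(x),\Pi(y)]=i\delta(x-y)$. For real $f,h\in C_c^\infty(\R)$ we set
\begin{equation}\label{weyl}
W=W(f,h)=\e^{i\phi(f)}\e^{i\Pi(h)},\qquad\text{so that}\quad W^*\phi W=\phi-h,\quad W^*\Pi W=\Pi+f .
\end{equation}
For a bounded open interval $I$, let $\W(I)$ be the $*$-algebra spanned by the $W(f,h)$ with $f$ and $h$ supported in $I$, and let $\W=\bigcup_I\W(I)$. Translations act by $\alpha_x(W(f,h))=W(f(\cdot-x),h(\cdot-x))$.

Let $\omega^0$ be the $\beta$-KMS state of the free field, with dynamics $\tau^0$, GNS vector $\Omega^0$ and Liouvillian $\Ll^0$. In its GNS representation set $\Rr(I)=\W(I)''$, and let $\mathfrak A$ be the norm closure of $\bigcup_I\Rr(I)$. The cutoff interaction $V_l=\int_{-l}^l\wick{P(\phi(x))}\,\di x$ and its exponential $\e^{-V_l}$ belong to $\mathrm L^q$ of the Gaussian distribution of $\phi$ for all $q<\infty$. The operator $\Ll^0+V_l$ is essentially self-adjoint. Its closure $H^l$ generates a dynamics $\tau^l$, and the vector $\e^{-\beta H^l/2}\Omega^0$, which is given by the Feynman--Kac formula, defines a $(\tau^l,\beta)$-KMS state $\omega^l$ \cite{KL,GJ1}.

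\begin{theorem}[\cite{GJ2}, after \cite{HK}]\label{thmGJ}
For $A\in\Rr(I)$ and $t\in\R$, the operator $\tau^l_t(A)$ is independent of $l$ for large $l$. This defines a group $\tau$ of automorphisms of $\mathfrak A$ that commutes with the translations. As $l\to\infty$, the states $\omega^l$ converge weakly on $\mathfrak A$ to a $(\tau,\beta)$-KMS state $\omega$, which is translation invariant and normal on each $\Rr(I)$.
\end{theorem}

This is the state considered in the introduction, and $\M$ is the weak closure of $\mathfrak A$ in its GNS representation. By local normality, $\W\Omega$ is dense in $\mathcal H$. By the KMS condition, $\Omega$ is cyclic for $\M'$ and
\begin{equation}\label{kms}
\|\e^{-\beta\Ll/2}A\Omega\|=\|A^*\Omega\|,\qquad A\in\M .
\end{equation}

\subsection{Hamiltonians on the circle}

Let $S_L=\R/L\Z$, identified with $(-L/2,L/2]$. For $k\in\frac{2\pi}L\Z$ let $\varepsilon_k=\sqrt{k^2+m^2}$. On the Fock space $\mathcal F_L$ we have
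\begin{equation}
\phi(x)=\sum_k\frac{a_k\e^{ikx}+a_k^*\e^{-ikx}}{\sqrt{2L\varepsilon_k}},\qquad
\Pi(x)=-i\sum_k\sqrt{\frac{\varepsilon_k}{2L}}\,\bigl(a_k\e^{ikx}-a_k^*\e^{-ikx}\bigr),
\end{equation}
and $H_{0,L}=\sum_k\varepsilon_ka_k^*a_k$. Each element of $\W$ acts on $\mathcal F_L$ when $L$ is large. We identify $\mathcal F_L$ with $\mathrm L^2$ of the vacuum distribution of $\phi$. By a \emph{polynomial vector} we mean a polynomial in finitely many Fourier modes of $\phi$. For a real polynomial $Q$ and a smooth real function $g$ on $S_L$, let
\begin{equation}
\Theta_Q(g)=\int_{S_L}g(x)\,\wick{Q(\phi(x))}\,\di x .
\end{equation}

We use the following classical facts; see \cite{GlJ,SHK,Si,HK,GJ2}.
\begin{description}
\item[(a)] $\Theta_Q(g)\in\mathrm L^q$ for all $q<\infty$, with continuous dependence on $g$. The operator $H_{0,L}+\Theta_P(1)$ is essentially self-adjoint. Its closure $H_L$ has a simple lowest eigenvalue with a strictly positive eigenfunction, and $\e^{-sH_L}$ is trace class for $s>0$.

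\item[(b)] Let $\tau^L_t(X)=\e^{itH_L}X\e^{-itH_L}$, and let $\Rr_L(I)$ be the von Neumann algebra generated by $\W(I)$ on $\mathcal F_L$. If $\bar I+[-|t|,|t|]\subset I'\subset S_L$, then $\tau^L_t(\Rr_L(I))\subset\Rr_L(I')$.

\item[(c)] Let $(\phi_s)$ be the stationary Markov process generated by $H_{0,L}$. Then $\la\chi,\e^{-sH_L}\psi\ra=\E\{\bar\chi(\phi_0)\,G\,\psi(\phi_s)\}$, where the Feynman--Kac weight $G$ has moments of all orders. By Nelson's hypercontractive estimate \cite{N} and H\"older's inequality, for each $s>0$ there are $q_1\in(1,2)$ and $q_2<\infty$ such that, for any random variable $G$,
\begin{equation}\label{hyper}
\bigl|\E\{\bar\chi(\phi_0)\,G\,\psi(\phi_s)\}\bigr|\le\|G\|_{q_2}\|\chi\|_{q_1}\|\psi\|_{q_1}.
\end{equation}
\end{description}

For $2<q<\infty$ let $\D_q=\D(H_{0,L})\cap\mathrm L^q$, with the norm $\|H_{0,L}\psi\|_2+\|\psi\|_q$, and let $\D=\bigcup_{q>2}\D_q$. By H\"older's inequality, each $\Theta_Q(g)$ is bounded from $\D_q$ to $\mathcal F_L$.

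\begin{lemma}\label{lemdomain}
Polynomial vectors are dense in $\D_q$. For each $s>0$ there is $q>2$ such that $\e^{-sH_L}$ is bounded from $\mathcal F_L$ to $\D_q$.
\end{lemma}

\begin{proof}
If $\psi\in\D_q$, then $\e^{-\delta H_{0,L}}\psi\to\psi$ in $\D_q$ as $\delta\downarrow0$. The operator $\e^{-\delta H_{0,L}}$ is bounded from $\mathrm L^q$ to $\D_q$ and preserves the polynomial vectors, which are dense in $\mathrm L^q$. This gives the first assertion.

By \eqref{hyper}, $\e^{-sH_L}$ is bounded from $\mathcal F_L$ to $\mathrm L^q$ for some $q>2$. If $\psi$ is in its range and $\chi$ is a polynomial vector, then $\la H_{0,L}\chi,\psi\ra=\la\chi,H_L\psi-\Theta_P(1)\psi\ra$. The polynomial vectors are a core for $H_{0,L}$, so the second assertion follows.
\end{proof}

The Gibbs state on the circle is
\begin{equation}
\omega_L(X)=\tr(\sigma X\sigma),\qquad \sigma=\sigma_L=\bigl(\tr\e^{-\beta H_L}\bigr)^{-1/2}\,\e^{-\beta H_L/2}.
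\end{equation}
It is translation invariant. We write $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm.

\subsection{The thermodynamic limit of the periodic Gibbs states}

\begin{proposition}\label{proplimit}
Let $A,B\in\W$.
\begin{description}
\item[(i)] $\omega_L(B\,\tau^L_z(A))\to\omega(B\,\tau_z(A))$ as $L\to\infty$, for $0<\operatorname{Im}z<\beta$.
\item[(ii)] $\omega(B\,\alpha_x(A))-\omega(B)\,\omega(A)$ decays exponentially in $|x|$. In particular, $\ker\Pp=\mathbb C\Omega$.
\item[(iii)] For real $f\in C_c^\infty(\R)$ and any real polynomial $Q$, the quantities
\[
\|\Theta_Q(f)\sigma\|_\HS,\qquad\|\Pi(f)\sigma\|_\HS,\qquad L^{-1}\omega_L(\Theta_Q(1)),\qquad L^{-1}\omega_L(H_{0,L})
\]
stay bounded as $L\to\infty$.
\end{description}
\end{proposition}

The proof uses the exchange of space and imaginary time, as in \cite{HK,GJ2}. Let $\Phi$ be the centered Gaussian field with covariance $(-\Delta+m^2)^{-1}$ on the cylinder $S_\beta\times\R$ or on the torus $S_\beta\times S_L$. We write $\Phi_s=\Phi(s,\cdot)$ and $\V_r=\int_{S_\beta\times[-r,r]}\wick{P(\Phi)}$. Let $\mu^l$ be the probability measure on the cylinder with density proportional to $\e^{-\V_l}$, and let $\mu_L$ be the one on the torus with density proportional to $\e^{-\V_{L/2}}$.

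Call a function $F$ of the field in the strip $|x|\le r$ \emph{admissible} if $F\e^{-\V_r}$ has Gaussian moments of all orders on the cylinder. On the cylinder, $x\mapsto\Phi(\cdot,x)$ is the Markov process generated by $H_{0,\beta}$. Hence, by \eqref{hyper}, an admissible $F$ defines a bounded operator $\T_F$ on $\mathcal F_\beta$ by
\[
\la\chi,\T_F\psi\ra=\E\bigl\{\bar\chi(\Phi(\cdot,-r))\,F\e^{-\V_r}\,\psi(\Phi(\cdot,r))\bigr\}.
\]
The Feynman--Kac formula in the variable $x$ gives
\begin{equation}\label{transfer}
\int F\,\di\mu^l=\frac{\la\e^{-(l-r)H_\beta}1,\T_F\,\e^{-(l-r)H_\beta}1\ra}{\la1,\e^{-2lH_\beta}1\ra},\qquad
\int F\,\di\mu_L=\frac{\tr\bigl(\T_F\,\e^{-(L-2r)H_\beta}\bigr)}{\tr\e^{-LH_\beta}} .
\end{equation}
Let $\Psi$ be the normalized ground state of $H_\beta$, with eigenvalue $E_0$. By (a), both expressions in \eqref{transfer} converge, and
\begin{equation}\label{samelimit}
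\lim_{l\to\infty}\int F\,\di\mu^l=\lim_{L\to\infty}\int F\,\di\mu_L=\e^{2rE_0}\la\Psi,\T_F\Psi\ra .
\end{equation}

To apply this we need a Feynman--Kac formula for Weyl operators that involve $\Pi$. Let $W_j=W(f_j,h_j)$ and $0\le s_1<\dots<s_n<\beta$. Let $\mathfrak s$ be the $\beta$-periodic function equal to $\frac12-\frac s\beta$ on $(0,\beta)$, and set
\[
u(s,x)=u_s(x)=\sum_j\mathfrak s(s-s_j)\,h_j(x).
\]
Thus $u$ jumps by $h_j$ at time $s_j$. With $\varepsilon^2=-\partial_x^2+m^2$, define
\begin{equation}
F_0=\exp\Bigl(i\sum_j\la f_j,\Phi_{s_j}+u_{s_j-}\ra-\int\bigl(\Phi+\tfrac12u\bigr)\,\varepsilon^2u-\frac1{2\beta}\Bigl\|\sum_jh_j\Bigr\|_2^2\Bigr),
\end{equation}
where the integral is over $s$ and $x$.

\begin{lemma}\label{lemFK}
The function $F=F_0\exp\int\bigl(\wick{P(\Phi)}-\wick{P(\Phi+u)}\bigr)$ is admissible, and for large $l$ and $L$,
\begin{equation}\label{FK}
\omega^l\bigl(\tau^l_{is_1}(W_1)\cdots\tau^l_{is_n}(W_n)\bigr)=\int F\,\di\mu^l,\qquad
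\omega_L\bigl(\tau^L_{is_1}(W_1)\cdots\tau^L_{is_n}(W_n)\bigr)=\int F\,\di\mu_L .
\end{equation}
\end{lemma}

\begin{proof}
Let all the test functions be supported in $(-r,r)$. Then $F\e^{-\V_r}=F_0\,\e^{-\V_r(\Phi+u)}$. By Jensen's inequality, the last factor is at most $\beta^{-1}\int_0^\beta\e^{-\beta V_r(\Phi_s+u_s)}\di s$. This has moments of all orders, since $u_s$ is bounded in the Cameron--Martin space of $\Phi_s$. So $F$ is admissible.

We prove the first identity; the proof of the second is the same. For the free field the assertion is
\begin{equation}\label{FKfree}
\omega^0\bigl(\tau^0_{is_1}(W_1)\cdots\tau^0_{is_n}(W_n)\bigr)=\E F_0 .
\end{equation}
Both sides are exponentials of quadratic forms in the test functions, diagonal in the spatial momentum. For one mode let $G$ be the $\beta$-periodic Green function of $-\partial_s^2+\varepsilon^2$. For $0<s<\beta$ the free two-point functions are
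\[
\omega^0(\phi\,\tau^0_{is}\phi)=G(s),\qquad
\omega^0(\Pi\,\tau^0_{is}\phi)=-\omega^0(\phi\,\tau^0_{is}\Pi)=iG'(s),\qquad
\omega^0(\Pi\,\tau^0_{is}\Pi)=\varepsilon^2G(s).
\]
The Gaussian integral $\E F_0$ produces the same form, because $\mathfrak s'=\delta-\beta^{-1}$ gives $\mathfrak s-\varepsilon^2G*\mathfrak s=-G'$ and $G'*\mathfrak s=G-(\beta\varepsilon^2)^{-1}$.

Now perturb by a real linear combination $V$ of operators $W(f,0)$. Applying \eqref{FKfree} to each term of the Dyson series for the perturbed KMS state \cite{DJP}, we find that the perturbed correlation function equals
\begin{equation}\label{FKV}
\E\Bigl\{F_0\,\e^{-\int_0^\beta V(\Phi_s+u_s)\,\di s}\Bigr\}\Big/\,\E\Bigl\{\e^{-\int_0^\beta V(\Phi_s)\,\di s}\Bigr\}.
\end{equation}
This extends to all bounded real functions $V$ of $\phi$ by bounded almost everywhere approximation, under which the perturbed dynamics and KMS vector converge strongly \cite{DJP}.

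Finally, take $V=\max(-N,\min(V_l,N))$ and let $N\to\infty$. The dynamics converge strongly because $\Ll^0+V_l$ is essentially self-adjoint. The KMS vectors and the expression \eqref{FKV} converge by dominated convergence, using Jensen's inequality as above. The real time correlation functions therefore converge, and so do their bounded analytic continuations.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proplimit}]
We may assume that $A$ and $B$ are Weyl operators.

(i) The functions $\omega^l(B\,\tau^l_z(A))$ are bounded by $1$ in the strip. By Theorem~\ref{thmGJ} they converge to $\omega(B\,\tau_z(A))$ on both of its edges, hence also inside. By \eqref{samelimit} and \eqref{FK}, $\omega_L(B\,\tau^L_z(A))$ has the same limit for $z=is$ with $0<s<\beta$. Vitali's theorem gives (i).

(ii) Apply Lemma~\ref{lemFK}, with $n=1$, to the Weyl operator $B\,\alpha_x(A)$. For $x>2r$ the function $F$ is the product of the function $F_B$ belonging to $B$ and a translate of the function $F_A$ belonging to $A$. Therefore
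\[
\omega(B\,\alpha_x(A))=\e^{4rE_0}\bigl\la\Psi,\T_{F_B}\,\e^{-(x-2r)(H_\beta-E_0)}\,\T_{F_A}\Psi\bigr\ra .
\]
Since $E_0$ is simple and isolated, (ii) follows for $x\to+\infty$. For $x\to-\infty$, exchange $A$ and $B$.

(iii) The function $F=\Theta_Q(f)(\Phi_0)^2$ is admissible, and $\|\Theta_Q(f)\sigma\|_\HS^2=\int F\,\di\mu_L$. This bounds the first quantity, and by translation invariance also the third.

The Gaussian expectation of $\e^{-\V_{L/2}}$ on the torus can be computed in either direction, which gives
\[
\frac{\tr\e^{-\beta H_L}}{\tr\e^{-\beta H_{0,L}}}=\frac{\tr\e^{-LH_\beta}}{\tr\e^{-LH_{0,\beta}}} .
\]
Thus $Z_L(\beta,P)=\tr\e^{-\beta H_L}$ satisfies $\log Z_L(\beta,P)=O(L)$, for any $\beta$ and $P$. The eigenvectors of $H_L$ lie in $\D$ by Lemma~\ref{lemdomain}, and Jensen's inequality in this basis yields
\[
Z_L(\tfrac\beta2,2P)=\tr\e^{-\beta(H_L-H_{0,L}/2)}\ge Z_L(\beta,P)\,\e^{\beta\omega_L(H_{0,L})/2}.
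\]
Hence $\omega_L(H_{0,L})=O(L)$.

Lastly, let $\hat f(k)=L^{-1/2}\int f(x)\e^{-ikx}\di x$. Since $\omega_L(a_k^*a_{k'})=0$ for $k\ne k'$,
\[
\|\Pi(f)\sigma\|_\HS^2\le\sum_k\varepsilon_k|\hat f(k)|^2\bigl(2\omega_L(a_k^*a_k)+1\bigr)
\le\frac2L\,\|f\|_1^2\,\omega_L(H_{0,L})+\sum_k\varepsilon_k|\hat f(k)|^2 ,
\]
and the right side is bounded in $L$.
\end{proof}

\section{Energy and momentum densities}\label{secdens}

In this section we work on $S_L$ with $L\ge1$. All test functions are smooth and real.

\subsection{The densities and their action on Weyl operators}

Let $j_\pm=(\Pi\pm\phi')/\sqrt2$. For a sequence $a(k)$ write
\[
[a](x)=\frac1L\sum_ka(k)\,\e^{ikx},\qquad(a*a)(q)=\frac1L\sum_ka(k)\,a(q-k).
\]
In the Fock vacuum we have
\begin{equation}\label{twopoint}
\begin{gathered}
\la j_\pm(x)j_\pm(y)\ra=[w_\pm](x-y),\qquad
\la j_+(x)j_-(y)\ra=[m^2/4\varepsilon](x-y),\\
\la j_\pm(x)\phi(y)\ra=-\tfrac i{\sqrt2}\,[v_\pm](x-y),
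\end{gathered}
\end{equation}
where
\begin{equation}
w_\pm(k)=\max(\mp k,0)+r(k),\qquad r(k)=\frac{(\varepsilon_k-|k|)^2}{4\varepsilon_k}\le\frac{m^4}{4\varepsilon_k^3},\qquad
v_\pm(k)=\frac12\Bigl(1\mp\frac k{\varepsilon_k}\Bigr).
\end{equation}
For each of the sequences $a$ in \eqref{twopoint}, the sum $(a*a)(q)$ converges absolutely and grows at most polynomially in $q$.

Define $T_\pm(g)=\frac12\int g\,j_\pm^2$, normal ordered in the $a_k$ and $a_k^*$. These operators are $H_{0,L}$-bounded. Indeed, the squared $\ell^2$ norm of the pair creation kernel is a multiple of $\sum_q(w_\pm*w_\pm)(q)|\hat g(q)|^2<\infty$, so the pair terms are bounded relative to the number operator. The remaining term is the second quantization of a symmetric one-particle operator $b$. Since $w_\pm\le\varepsilon$ and $g$ is smooth, both $b\varepsilon^{-1}$ and $\varepsilon^{-1/2}b\varepsilon^{-1/2}$ are bounded. Hence $(\sum_ib_i)^2\le c\,(\sum_i\varepsilon_i)^2$ in every sector, with the same $c$.

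With $U(\lambda)=\frac12m^2\lambda^2+P(\lambda)$, we set
\begin{equation}
K(g)=T_+(g)+T_-(g),\qquad p(g)=T_+(g)-T_-(g),\qquad e(g)=K(g)+\Theta_U(g).
\end{equation}
The symbols of $K(g)$ and $p(g)$ are $\frac12\int g(\Pi^2+\phi'^2)$ and $\int g\,\Pi\phi'$. These operators are symmetric on $\D$ and bounded from each $\D_q$ to $\mathcal F_L$. The operator $e(1)$ equals $H_L$ up to a constant, and $p(1)$ generates the translations: $\alpha_x(X)=\e^{ixp(1)}X\e^{-ixp(1)}$. If $Y$ is any of these operators, or $\Theta_Q(g)$, then $Y\sigma$ is trace class by Lemma~\ref{lemdomain}.

A Weyl operator $W=W(f,h)$ preserves $\D(H_{0,L})$. It maps $\mathrm L^q$ into $\mathrm L^{q'}$ for $q'<q$, by the Cameron--Martin formula. So it preserves $\D$, and by \eqref{weyl} we have on $\D$
\begin{align}
[p(g),W]&=W\int g\,\bigl(f\phi'-h'\Pi-fh'\bigr),\label{pW}\\
[e(g),W]&=W\int g\,\Bigl(f\Pi-h'\phi'+\tfrac12f^2+\tfrac12h'^2+\wick{U(\phi-h)}-\wick{U(\phi)}\Bigr).\label{eW}
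\end{align}

\begin{lemma}\label{lemlocal}
Let $A\in\W(I)$.
\begin{description}
\item[(i)] The commutators $[p(g),A]$ and $[e(g),A]$ depend only on the restriction of $g$ to $I$. If this restriction is fixed, then $\|[e(g),A]\sigma\|_\HS$ stays bounded as $L\to\infty$.
\item[(ii)] The convergence in Proposition~\ref{proplimit}(i) holds also for real $z$, and $A\Omega\in\D(\Ll)$.
\end{description}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{pW}, \eqref{eW} and Proposition~\ref{proplimit}(iii).

In particular, $\|[H_L,A]\sigma\|_\HS\le c$. So the derivative of $\omega_L(B\,\tau^L_z(A))$ is bounded by $c\|B\|$ for $0\le\operatorname{Im}z\le\beta/2$, and the convergence extends to the real axis. Passing to the limit in $\|(\tau^L_t(A)-A)\sigma\|_\HS\le c|t|$ we get $\|(\e^{it\Ll}-1)A\Omega\|\le c|t|$, which proves (ii).
\end{proof}

\subsection{Commutators of the densities}

For symmetric operators $X$ and $Y$ on $\D$, we let $[X,Y]$ denote the form $\la X\psi,Y\chi\ra-\la Y\psi,X\chi\ra$.

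\begin{proposition}\label{propcomm}
As forms on $\D$,
\begin{align}
i[H_L,e(g)]&=-p(g'),\label{He}\\
i[p(f),e(g)]&=K(f'g-fg')-\Theta_U((fg)')-\tfrac1{4\pi}\Theta_{U''}(f'g)+c_L(f,g),\label{pe}
\end{align}
where $c_L(f,g)$ is a real number. There is a constant $c$, independent of $L\ge1$, such that
\begin{equation}\label{schwinger}
|c_L(g',g)|\le c\,\bigl(\|g'\|_2^2+\|g''\|_2^2\bigr).
\end{equation}
\end{proposition}

Equation \eqref{He} says that the energy current is the momentum density. It is the only way in which Lorentz invariance enters the argument.

\begin{proof}
All terms are continuous forms on $\D_q$, so by Lemma~\ref{lemdomain} it suffices to consider polynomial vectors. We apply Wick's theorem. The uncontracted momenta range over a finite set, and the sums over contracted momenta converge absolutely by the remark following \eqref{twopoint}. The change from Fock ordering to $\wick{\,\cdot\,}$ commutes with differentiation of polynomials, so it does not affect the formulas below.

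Since $T_\pm$ is quadratic, there are at most two contractions. The terms without contractions cancel in a commutator. Those with one contraction give the normal ordered Poisson bracket, which is computed from
\[
i[T_\pm(f),j_\pm]=\pm(fj_\pm)',\qquad[T_\pm(f),j_\mp]=0,\qquad i[T_\pm(f),\phi]=fj_\pm/\sqrt2 .
\]
A double contraction has the kernel $[a]^2=[a*a]$, with $a$ as in \eqref{twopoint}. Reversing the order of the factors conjugates this kernel. The commutator therefore involves only
\[
a^\circ(q)=(a*a)(q)-(a*a)(-q).
\]

For the even sequence $a=m^2/4\varepsilon$ we have $a^\circ=0$. Since $v_\pm(k)+v_\pm(-k)=1$,
\[
v_\pm^\circ(q)=\frac1L\sum_k\bigl(v_\pm(k)-v_\pm(k-q)\bigr)=\mp\frac q{2\pi}.
\]
Since $r$ is even, $w_+^\circ=-w_-^\circ$, and for $q>0$
\begin{equation}\label{wodd}
0\le w_-^\circ(q)=\frac1L\sum_{0<k<q}k(q-k)+\frac{2q}L\sum_kr(k)\le c\,(q^3+q).
\end{equation}

We conclude that $[T_+(f),T_-(g)]=0$, and that
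\begin{align}
i[T_\pm(f),T_\pm(g)]&=\pm T_\pm(f'g-fg')\pm\tfrac12c_L(f,g),\label{TT}\\
i[T_\pm(f),\Theta_U(g)]&=\frac1{\sqrt2}\int fg\,\wick{j_\pm U'(\phi)}\mp\frac1{8\pi}\Theta_{U''}(f'g),\label{TTheta}
\end{align}
with $c_L(f,g)=i\iint f(x)g(y)\,[w_+^\circ](x-y)\,\di x\,\di y$. The bound \eqref{schwinger} follows from \eqref{wodd} and Parseval's identity.

Adding the two signs gives $i[K(f),K(g)]=p(f'g-fg')$, and shows that $i[K(f),\Theta_U(g)]$ is symmetric in $f$ and $g$. The operators $\Theta_U(f)$ and $\Theta_U(g)$ commute. Hence $i[e(f),e(g)]=p(f'g-fg')$, and $f=1$ gives \eqref{He}. Subtracting the two signs gives \eqref{pe}, since $\wick{\phi'U'(\phi)}=\partial_x\wick{U(\phi)}$.
\end{proof}

\subsection{The effect of a local boost on the Gibbs state}

We measure the failure of the Gibbs state to commute with $e(g)$ by
\begin{equation}\label{xi}
\xi(g)=i\bigl(e(g)\sigma-(e(g)\sigma)^*\bigr).
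\end{equation}
The point of the next estimate is that only derivatives of $g$ appear in it.

\begin{proposition}\label{propxi}
There is a constant $c$ such that, for all large $L$ and all $g$,
\begin{equation}
\|\xi(g)\|_\HS^2\le c\,\bigl(\|g'\|_2^2+\|g''\|_2^2\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Write $e=e(g)$ and $p=p(g')$. Let $\{\psi_a\}\subset\D$ be an orthonormal basis of eigenvectors of $H_L$, with eigenvalues $E_a$ and Gibbs weights $\rho_a$. By \eqref{He}, the matrix elements satisfy $(E_b-E_a)e_{ba}=ip_{ba}$.

For $y,z>0$ the Cauchy--Schwarz inequality gives $(\sqrt y-\sqrt z)^2\le\frac14(y-z)\log(y/z)$. Thus
\begin{align*}
\|\xi(g)\|_\HS^2&=\sum_{a,b}|e_{ba}|^2\bigl(\sqrt{\rho_a}-\sqrt{\rho_b}\bigr)^2
\le\frac\beta4\sum_{a,b}|e_{ba}|^2(\rho_a-\rho_b)(E_b-E_a)\\
&=\frac\beta2\sum_a\rho_a\,i\la e\psi_a,p\psi_a\ra=-\frac\beta4\,\omega_L\bigl(i[p,e]\bigr).
\end{align*}
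The rearrangement is allowed because $\sum_{a,b}\rho_a|e_{ba}||p_{ba}|\le\|e\sigma\|_\HS\|p\sigma\|_\HS<\infty$.

By translation invariance, $\omega_L(K(f))=\kappa_L\int f$ and $\omega_L(\Theta_Q(f))=\theta_{Q,L}\int f$ for all $f$. The numbers $\theta_{Q,L}$ stay bounded by Proposition~\ref{proplimit}(iii). So does $\kappa_L$, because $K(1)$ differs from $H_{0,L}-\frac12m^2\Theta_{\lambda^2}(1)$ by a constant that tends to zero as $L\to\infty$. Taking $f=g'$ in \eqref{pe} and integrating by parts, we get
\[
-\omega_L\bigl(i[p,e]\bigr)=\Bigl(2\kappa_L-\frac{\theta_{U'',L}}{4\pi}\Bigr)\|g'\|_2^2-c_L(g',g).
\]
The proposition now follows from \eqref{schwinger}.
\end{proof}

\section{The Liouvillian and return to equilibrium}

We can now prove the results stated in the introduction. For $A,B\in\W$ we set
\begin{equation}\label{C}
C(t,x)=\omega\bigl(B\,\tau_{t+i\beta/2}\alpha_x(A)\bigr)=\bigl\la\e^{-\beta\Ll/2}B^*\Omega,\e^{i(t\Ll+x\Pp)}A\Omega\bigr\ra .
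\end{equation}
By \eqref{kms} and Lemma~\ref{lemlocal}(ii), the functions $C$ and $\partial_tC$ are bounded and continuous.

\subsection{A Ward inequality for boosts}

\begin{theorem}\label{thmward}
For $A,B\in\W$ there are constants $c$ and $T_0$ with the following property. If $T\ge T_0$ and $w\in C_c^\infty((-T,T)^2)$, then
\begin{equation}\label{ward}
\Bigl|\iint C\,(t\partial_x+x\partial_t)w\,\di t\,\di x\Bigr|
\le c\,\|w\|_1+c\sqrt T\,\bigl(\|A_w\Omega\|+\|A_w^*\Omega\|\bigr),
\end{equation}
where $A_w=\iint w(t,x)\,\tau_t\alpha_x(A)\,\di t\,\di x$.
\end{theorem}

\begin{proof}
Choose $T_0\ge1$ with $A,B\in\W((-T_0,T_0))$. Fix a real $\gamma\in C_c^\infty(-5,5)$ with $\gamma(x)=x$ on $[-4,4]$, and let $g(x)=T\gamma(x/T)$. We work on a large circle, of length $L\ge10T$, and write $\tau$ for $\tau^L$ until the last step. By Proposition~\ref{propxi}, $\xi=\xi(g)$ satisfies
\begin{equation}\label{xiT}
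\|\xi\|_\HS\le c\sqrt T .
\end{equation}
The function
\[
C_L(t,x)=\omega_L\bigl(B\,\tau_{t+i\beta/2}\alpha_x(A)\bigr)=\tr\bigl(B\sigma\,\tau_t\alpha_x(A)\,\sigma\bigr)
\]
is continuously differentiable, because $H_L\sigma$ and $p(1)\sigma$ are Hilbert--Schmidt.

We need commutators with bounded operators that may not preserve $\D$. For a Hilbert--Schmidt operator $y$ and bounded operators $Z$ and $X$, define
\begin{equation}
\Gamma(y;Z,X)=i\tr\bigl(Zy^*X\sigma-Z\sigma Xy\bigr).
\end{equation}
This expression is real linear in $y$, $\sigma$-weakly continuous in $X$, and unchanged when $\tau_s$ is applied to all three arguments. If $Y$ is one of the densities and $X\in\W$, then
\begin{equation}\label{GammaW}
\Gamma(Y\sigma;Z,X)=\tr\bigl(Z\sigma\,i[Y,X]\,\sigma\bigr).
\end{equation}
Cyclicity of the trace gives, for all bounded $Z$ and $X$,
\begin{equation}\label{Gammasym}
\Gamma(e(g)\sigma;Z,X)+\Gamma(e(g)\sigma;X,Z)=-\tr\bigl(Z\xi X\sigma+Z\sigma X\xi\bigr).
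\end{equation}

Let $I=(-4T,4T)$. We claim that for bounded $Z$ and all $X\in\Rr_L(I)$,
\begin{equation}\label{Gammap}
\Gamma(p(g')\sigma;Z,X)=\Gamma(p(1)\sigma;Z,X)=\partial_a\tr\bigl(Z\sigma\,\alpha_a(X)\,\sigma\bigr)\big|_{a=0}.
\end{equation}
Since $g'=1$ on $I$, the first equality holds for $X\in\W(I)$ by \eqref{GammaW} and Lemma~\ref{lemlocal}(i). It extends to $\Rr_L(I)$ by $\sigma$-weak continuity. The second holds for every bounded $X$, as one sees by differentiating $\e^{-iap(1)}\sigma$ in the Hilbert--Schmidt norm.

Comparing matrix elements between eigenvectors of $H_L$, we obtain from \eqref{He} that
\begin{equation}\label{flow}
\tau_t(e(g)\sigma)-e(g)\sigma=-\int_0^t\tau_s(p(g')\sigma)\,\di s .
\end{equation}
Let $|t|,|x|\le T$ and $X=\tau_t\alpha_x(A)$. For $s$ between $0$ and $t$, the finite speed of propagation (b) gives $\tau_{-s}(X)\in\Rr_L(I)$. Hence, by \eqref{Gammap},
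\[
\Gamma\bigl(\tau_s(p(g')\sigma);B,X\bigr)=\Gamma\bigl(p(g')\sigma;\tau_{-s}(B),\tau_{-s}(X)\bigr)=\partial_xC_L(t,x),
\]
independently of $s$. Inserting \eqref{flow} in $\Gamma(\,\cdot\,;B,X)$ we find
\begin{equation}\label{key}
\Gamma\bigl(e(g)\sigma;\tau_{-t}(B),\alpha_x(A)\bigr)-\Gamma\bigl(e(g)\sigma;B,X\bigr)=-t\,\partial_xC_L(t,x).
\end{equation}

We evaluate the two terms on the left. Below, $O(1)$ denotes a quantity bounded uniformly in $t$, $x$, $T$ and $L$. For the first term, write $g=x+g_x$, where $x$ stands for the constant function. Then $e(g)=x\,e(1)+e(g_x)$, and $g_x(x+y)=y$ for $|y|\le T_0$. By translation invariance and Lemma~\ref{lemlocal}(i), $\|[e(g_x),\alpha_x(A)]\sigma\|_\HS=O(1)$. So \eqref{GammaW} gives
\[
\Gamma\bigl(e(g)\sigma;\tau_{-t}(B),\alpha_x(A)\bigr)=x\,\partial_tC_L(t,x)+O(1).
\]
For the second term we use \eqref{Gammasym}, together with
\[
|\Gamma(e(g)\sigma;X,B)|\le\|A\|\,\|[e(g),B]\sigma\|_\HS=O(1).
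\]
Thus \eqref{key} becomes the Ward identity
\begin{equation}\label{wardL}
(t\partial_x+x\partial_t)C_L(t,x)=-\tr\bigl(B\xi\,\tau_t\alpha_x(A)\,\sigma+B\sigma\,\tau_t\alpha_x(A)\,\xi\bigr)+O(1).
\end{equation}

Multiply by $w$, integrate by parts, and use \eqref{xiT}. With $A_w$ formed on the circle, the result is
\[
\Bigl|\iint C_L\,(t\partial_x+x\partial_t)w\,\di t\,\di x\Bigr|\le c\,\|w\|_1+c\sqrt T\,\bigl(\|A_w\sigma\|_\HS+\|A_w^*\sigma\|_\HS\bigr).
\]
The left side and the squares of the two Hilbert--Schmidt norms are integrals, against fixed integrable functions, of uniformly bounded two-point functions of elements of $\W$. These converge pointwise as $L\to\infty$, by Proposition~\ref{proplimit}(i) and Lemma~\ref{lemlocal}(ii). Dominated convergence gives \eqref{ward}.
\end{proof}

\subsection{Absolute continuity of the spectrum}

We apply \eqref{ward} twice. The first application gives a modulus of continuity for the spectral measure. With it the right side of \eqref{ward} can be estimated more efficiently, and the second application gives square integrability in time.

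\begin{proof}[Proof of Theorem~\ref{thmac}]
Let $A=A^*\in\W$ and $B=A$. Let $\nu(\di E,\di k)$ be the joint spectral measure of $(\Ll,\Pp)$ in the vector $A\Omega$. By Lemma~\ref{lemlocal}(ii),
\begin{equation}\label{moment}
\int E^2\,\di\nu<\infty .
\end{equation}
For real $f\in C_c^\infty(\R)$ let $\tilde f(k)=\int f(x)\e^{ikx}\di x$, let $\nu_f$ be the marginal in $E$ of $|\tilde f(k)|^2\nu$, and let
\[
C_f(t)=\int C(t,x)f(x)\,\di x=\int\e^{itE}\,\tilde f(k)\,\e^{-\beta E/2}\,\di\nu .
\]
In this proof constants may depend on $A$ and $f$, and $T$ is large.

Take $w(t,x)=u(t)f(x)$ in \eqref{ward}, with $u\in C_c^\infty(-T,T)$. Since $\partial_tC$ is bounded, the term containing $x\partial_tw$ is at most $c\|u\|_1$. Also $A_w^*=A_{\bar w}$. Hence
\begin{equation}\label{wardf}
\Bigl|\int t\,u(t)\,C_{f'}(t)\,\di t\Bigr|\le c\,\|u\|_1+c\sqrt T\,\Bigl(\|\tilde u\|_{\mathrm L^2(\nu_f)}+\|\tilde{\bar u}\|_{\mathrm L^2(\nu_f)}\Bigr).
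\end{equation}

The bound $|\tilde u|\le\|u\|_1$ in \eqref{wardf} shows that $|t\,C_{f'}(t)|\le c\sqrt T$ for $|t|<T$. Therefore
\begin{equation}\label{half}
|C_{f'}(t)|\le c\,(1+|t|)^{-1/2}\qquad\text{for every real }f\in C_c^\infty(\R).
\end{equation}

Suppose from now on that $\int f=0$, and let $\check f(x)=f(-x)$. The convolution $f*\check f$ has integral zero, so it is the derivative of a test function, and its Fourier transform is $|\tilde f|^2$. By \eqref{half}, the positive measure $\e^{-\beta E/2}\nu_f$ has a Fourier transform that is $O(|t|^{-1/2})$. Integrating against the Fej\'er kernel, we see that this measure gives mass at most $cT^{-1/2}$ to any interval $J$ of length $1/T$. If $J$ lies below $(\log T)/(2\beta)$, it follows that $\nu_f(J)\le cT^{-1/4}$. For the other intervals we use \eqref{moment}. In both cases
\begin{equation}\label{modulus}
\nu_f(J)\le c\,(\log T)^{-2}.
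\end{equation}

Partition $\R$ into intervals $J$ of length $1/T$. Since $u$ is supported in $(-T,T)$, we have $\|\tilde u'\|_2\le T\|\tilde u\|_2$, and so
\[
\sum_J\sup_J|\tilde u|^2\le T\|\tilde u\|_2^2+2\|\tilde u\|_2\|\tilde u'\|_2\le6\pi T\|u\|_2^2 .
\]
With \eqref{modulus} this gives $\|\tilde u\|_{\mathrm L^2(\nu_f)}\le c\sqrt T\,(\log T)^{-1}\|u\|_2$, and the same bound for $\bar u$. Moreover $\|u\|_1\le\sqrt{2T}\,\|u\|_2$. By duality, \eqref{wardf} yields $\|t\,C_{f'}\|_{\mathrm L^2(-T,T)}\le cT/\log T$, whence
\[
\int_{T/2\le|t|\le T}|C_{f'}(t)|^2\,\di t\le c\,(\log T)^{-2}.
\]
Summing over $T=2^n$, we conclude that $C_{f'}\in\mathrm L^2(\R)$.

Now take $f=-(\eta*\check\eta)'$ with $\eta\in C_c^\infty(\R)$ real. Then $C_{f'}$ is the Fourier transform of the marginal in $E$ of the positive measure $k^2|\tilde\eta(k)|^2\e^{-\beta E/2}\nu$. That marginal is therefore absolutely continuous. Since $\eta$ is arbitrary, $\nu(N\times(\R\setminus\{0\}))=0$ for every Borel set $N$ of Lebesgue measure zero. In other words,
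\[
\mathbf 1_N(\Ll)\,\mathbf 1_{\R\setminus\{0\}}(\Pp)\,A\Omega=0 .
\]
The vectors $A\Omega$ with $A=A^*\in\W$ span a dense subspace, and $\mathbf 1_{\R\setminus\{0\}}(\Pp)$ is the projection onto $\{\Omega\}^\perp$ by Proposition~\ref{proplimit}(ii). Hence $\mathbf 1_N(\Ll)$ vanishes on $\{\Omega\}^\perp$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{correturn}]
By Theorem~\ref{thmac} and the Riemann--Lebesgue lemma, $\e^{it\Ll}$ converges weakly to the projection onto $\Omega$ as $t\to\pm\infty$. This is the first assertion. For $X\in\M'$ it gives
\[
\la X\Omega,\tau_t(A)X\Omega\ra=\la X^*X\Omega,\e^{it\Ll}A\Omega\ra\to\|X\Omega\|^2\,\omega(A).
\]
Since $\Omega$ is cyclic for $\M'$, every normal state is a norm limit of states of this form. The second assertion follows.
\end{proof}

\subsection{The rate of decay and the Kubo formula}

\begin{proof}[Proof of Theorem~\ref{thmrate}]
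We may assume that $\omega(A)=\omega(B)=0$. If $X$ is one of $A$, $A^*$, $B$, $B^*$, then Proposition~\ref{proplimit}(ii) and Young's inequality give
\begin{equation}\label{bessel}
\Bigl\|\int f(x)\,\alpha_x(X)\Omega\,\di x\Bigr\|\le c\,\|f\|_2,\qquad f\in C_c^\infty(\R).
\end{equation}
In \eqref{C}, move $\e^{ix\Pp}$ to the left vector. By \eqref{kms}, \eqref{bessel} and duality,
\begin{equation}\label{L2x}
\|C(t,\cdot)\|_{\mathrm L^2(\R)}+\|\partial_tC(t,\cdot)\|_{\mathrm L^2(\R)}\le c\,\bigl(\|A\Omega\|+\|\Ll A\Omega\|\bigr),\qquad t\in\R .
\end{equation}

Let $|t|$ be large, $R=\sqrt{|t|}$, and $f\in C_c^\infty(-R,R)$. Apply \eqref{ward} with $T=2|t|$ and $w=u\otimes f$, where $u\ge0$ has integral one and tends to the point mass at $t$. Using \eqref{bessel} for $A$ and $A^*$, we obtain
\[
\Bigl|\int\bigl(t\,C(t,x)f'(x)-x\,\partial_tC(t,x)f(x)\bigr)\di x\Bigr|\le c\,\|f\|_1+cR\,\|f\|_2\le cR\,\|f\|_2 .
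\]
By \eqref{L2x}, the second term on the left is also at most $cR\|f\|_2$. So $C(t,\cdot)$ has a weak derivative on $(-R,R)$, and $\|\partial_xC(t,\cdot)\|_{\mathrm L^2(-R,R)}\le cR/|t|=c/R$. Therefore, with norms taken in $\mathrm L^2(-R,R)$,
\[
|C(t,0)|^2\le\frac1{2R}\|C(t,\cdot)\|^2+2\,\|C(t,\cdot)\|\,\|\partial_xC(t,\cdot)\|\le\frac cR .
\]
This proves \eqref{rate}. A shift of the contour gives
\[
\omega(B\,\tau_t(A^\theta))=\int\theta(s+i\beta/2)\,C(t+s,0)\,\di s ,
\]
and the last assertion of the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corkubo}]
Let $G(z)=\omega(B\,\tau_z(A))$, so that $G(t+i\beta)=\omega(\tau_t(A)B)$ by the KMS condition. Cauchy's theorem on the rectangle $[0,R]\times[0,\beta]$ gives
\[
i\int_0^R\omega([\tau_t(A),B])\,\di t=\int_0^\beta\bigl(G(is)-G(R+is)\bigr)\,\di s .
\]
The function $G$ is bounded, and $G(R+is)=\la\e^{-s\Ll/2}B^*\Omega,\e^{iR\Ll}\e^{-s\Ll/2}A\Omega\ra$ tends to $\omega(B)\,\omega(A)$ for each $s\in[0,\beta]$, by Theorem~\ref{thmac}. Dominated convergence completes the proof.
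\end{proof}

\end{document}
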